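# Locally uniformly convex renorming by descent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Haydon's theorem that a Banach space whose dual norm is locally uniformly convex can be given an equivalent locally uniformly convex norm. The same proof applies when the dual norm is only weak\* locally uniformly convex, and when the given norm is only Fréchet differentiable.

## 1. Introduction

Convexity of a dual norm makes the norm of the predual smooth. Sometimes it also yields convexity in the predual, provided that we may pass to an equivalent norm. For uniform convexity this follows from the Enflo–Pisier theorem [1, §IV.4]. For strict convexity it fails, by an example in [3]. The intermediate case of locally uniformly convex (LUR) norms was settled by Haydon [4].

**Theorem A (Haydon).** *If the dual norm of a Banach space $Z$ is LUR, then $Z$ has an equivalent LUR norm. The new norm can be chosen so that its dual norm is LUR too.*

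As in [4], the second assertion follows from the first by Asplund averaging [1, §II.4]: a Banach space that has an equivalent LUR norm, and an equivalent norm with LUR dual, has an equivalent norm with both properties.

Haydon obtains the first assertion by renorming $C(K)$ for Namioka–Phelps compacta $K$. His proof combines an analysis of $\sigma$-isolated families, a norm defined by a fixed-point theorem, and a tree of closed sets that is shown to be finite. Martínez, Moltó, Orihuela and Troyanski [5] gave a second proof, through a characterization of the LUR renormable $C(K)$ spaces. We work in $Z$ itself, and need neither the theory of these compacta nor a characterization of renormability. The argument also proves more.

**Theorem B.** *A Banach space has an equivalent LUR norm in each of the following cases:*

1. *its dual norm is weak\* LUR;*
2. *its norm is Fréchet differentiable away from $0$.*

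Case (1) contains the first assertion of Theorem A and answers a question in [4, §2]. Case (2) was known under the additional assumption that the dual norm is Gâteaux differentiable; see [6]. As far as we know, the general case was open.

A compact Hausdorff space is *descriptive* if it has a $\sigma$-isolated network. Raja [8] proved that, for every such $K$, the space $C(K)$ has an equivalent norm whose dual norm is weak\* LUR. Together with Theorem B this gives the following statement, which includes Theorems B, C and D of [4].

**Corollary.** *If $K$ is a descriptive compact space, then $C(K)$ has an equivalent LUR norm.*

The plan of the proof is as follows. We construct countably many convex functions, and suppose that each is asymptotically affine on a sequence of segments $[x,x_r]$. We show that the segments can be translated, all by the same vector, so that this property persists and their common endpoint moves towards $0$. Ekeland's principle then takes the endpoint all the way to $0$. There the function $\|\cdot\|^2$ forces the lengths of the segments to tend to zero.

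Several ingredients come from earlier work. The well-ordering device in Section 3 goes back to Stone [9]. Its use in renorming is developed in [6, 7], and [6] also obtains LUR norms from the duality map. The supremum argument in Section 5 is a form of Deville's lemma [1, Lemma VII.1.1]. Applying that lemma recursively, at strongly attained suprema, is Haydon's idea [3, 4]. The descent step is familiar from greedy approximation [10]. What we add is to base the recursion on translations and to conclude with a variational principle.

## 2. Preliminaries

Throughout, $Z$ is a nonzero real Banach space, and $S$ and $S^*$ are the unit spheres of $Z$ and $Z^*$. A norm is *LUR* if $\|x_r-x\|\to0$ whenever $\|x\|=\|x_r\|=1$ and $\|x+x_r\|\to2$. A dual norm is *weak\* LUR* if these assumptions imply that $x_r\to x$ weak\*.

We use two standard facts. First, a convex function that is bounded on bounded sets is Lipschitz on bounded sets. Second, we use Ekeland's principle [2]: if $\varphi$ is continuous and bounded below on a nonempty complete metric space $(A,d)$, and $\varepsilon>0$, then some $y\in A$ satisfies
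$$\varphi(z)\ge\varphi(y)-\varepsilon\, d(y,z)\qquad\text{for all } z\in A.$$

The two cases of Theorem B can be treated together.

**Theorem C.** *Suppose that $\rho:S^*\times S^*\to[0,\infty)$ is symmetric and has the following properties, for all $f\in S^*$ and all sequences $(g_r)$ in $S^*$:*

- **(a)** *if $\rho(f,g_r)\to0$, then $g_r(z)\to f(z)$ for every $z\in Z$;*
- **(b)** *if $y\ne0$, $f(y)=\|y\|$ and $g_r(y)\to\|y\|$, then $\rho(f,g_r)\to0$.*

*Then $Z$ has an equivalent LUR norm.*

If the dual norm is LUR, or merely weak\* LUR, take
$$\rho(f,g)=2-\|f+g\|.$$
Then (a) holds by definition, and (b) holds because $\|f+g_r\|\ge(f+g_r)(y)/\|y\|\to2$.

If the norm of $Z$ is Fréchet differentiable, take $\rho(f,g)=\|f-g\|$. Then (a) is clear and (b) is Šmulyan's criterion [1, Theorem I.1.4].

Thus Theorem C implies Theorems A and B. We fix such a function $\rho$ and prove Theorem C in the remaining sections.

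## 3. Directions of descent

Fix a well-ordering $\preceq$ of $S$. For $f\in S^*$, let $v(f)$ be the first $u\in S$ with $f(u)>\frac12$. For positive integers $k$, put
$$D_k=\bigl\{f\in S^*:\ g(v(f))>\tfrac12\ \text{ for all } g\in S^* \text{ with } \rho(f,g)<1/k\bigr\}.$$

**Lemma 3.1.** *Let $y\neq0$, let $f\in S^*$ satisfy $f(y)=\|y\|$, and put $u=v(f)$. There are $k$ and $\delta>0$ such that $f\in D_k$ and*

- **(i)** *$g(y)\le\|y\|-\delta$ whenever $g\in D_k$ and $v(g)\ne u$;*
- **(ii)** *$\|y-tu\|\le\|y\|-t/2$ whenever $0<t\le\delta/2$.*

*Proof.* Since $f(u)>\frac12$, property (a) gives $k$ with $f\in D_k$. By (b), there is $\delta>0$ such that $\rho(f,g)<1/k$ for all $g$ in the slice
$$W=\{g\in S^*:g(y)>\|y\|-\delta\}.$$
Every $g\in W$ therefore satisfies $g(u)>\frac12$, and hence $v(g)\preceq u$. If also $g\in D_k$, the symmetry of $\rho$ gives $f(v(g))>\frac12$, and hence $u\preceq v(g)$. So $v(g)=u$ for all $g\in W\cap D_k$, which is (i).

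Now let $0<t\le\delta/2$. For $g\in W$ we have $g(y-tu)\le\|y\|-t/2$. For $g\in S^*\setminus W$ we have $g(y-tu)\le\|y\|-\delta+t\le\|y\|-t$. Taking the supremum over $g\in S^*$ gives (ii). ∎

## 4. Construction of the norm

Let $F:Z\to\mathbb R$ be convex and bounded on bounded sets. For positive integers $k,p$ with $D_k\neq\emptyset$, and rational $t>0$, define
$$(T_{k,p,t}F)(z)=\sup_{g\in D_k}\bigl[\,p\,g(z)+F\bigl(z-t\,v(g)\bigr)\bigr].$$
This function is again convex and bounded on bounded sets.

Let $\mathcal F$ consist of $F_0=\|\cdot\|^2$ and all functions obtained from it by finitely many of these operations. This family is countable, and we enumerate it as $F_0,F_1,\dots$. Set
$$c_n=\frac{2^{-n}}{1+\sup_{\|z\|\le n}|F_n(z)|},\qquad G(z)=\sum_{n=0}^\infty c_n\bigl(F_n(z)+F_n(-z)-2F_n(0)\bigr).$$
The terms are nonnegative, even and convex, and the series converges uniformly on bounded sets. Thus $G$ is even, convex and Lipschitz on bounded sets, with $G(0)=0$ and $G(z)\ge2\|z\|^2$.

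It follows that $\{z:G(z)\le1\}$ is the unit ball of an equivalent norm $|||\cdot|||$. By continuity, $G=1$ on its unit sphere. We shall prove that this norm is LUR.

Suppose, then, that $|||x|||=|||x_r|||=1$ and $|||x+x_r|||\to2$. We must show that the bounded sequence $h_r=\frac12(x_r-x)$ tends to $0$. For a convex function $F$ write
$$\Delta_rF(y)=F(y)-2F(y+h_r)+F(y+2h_r)\ \ge 0,$$
and define
$$A=\{y\in Z:\ \Delta_rF(y)\to0\text{ as }r\to\infty,\text{ for every }F\in\mathcal F\}.$$

**Lemma 4.1.** *The set $A$ is closed and contains $x$.*

*Proof.* Fix $F\in\mathcal F$. Since $(h_r)$ is bounded, the functions $\Delta_rF$ are Lipschitz on each bounded set, with a constant independent of $r$. So the set on which they tend to $0$ is closed. Intersecting over $F$ shows that $A$ is closed.

The midpoints $m_r=x+h_r$ satisfy $|||m_r|||\to1$, and $G(m_r/|||m_r|||)=1$ for large $r$. The Lipschitz property gives $G(m_r)\to1$. Since $G(x)=G(x_r)=1$, we obtain $\Delta_rG(x)\to0$. For each $n$ the function $G-c_nF_n$ is convex, so
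$$0\le c_n\Delta_rF_n(x)\le\Delta_rG(x)\to0.$$
Hence $x\in A$. ∎

## 5. Deville's argument with translations

**Proposition 5.1.** *If $y\in A$ and $y\ne0$, there are $u\in S$ and $t>0$ such that*
$$y-tu\in A\qquad\text{and}\qquad\|y-tu\|\le\|y\|-t/2.$$

*Proof.* Choose $f\in S^*$ with $f(y)=\|y\|$. Take $u,k,\delta$ from Lemma 3.1, and fix a rational $t\in(0,\delta/2]$. The required inequality is part (ii) of that lemma. It remains to show that $\Delta_rF(y-tu)\to0$ for each $F\in\mathcal F$.

Given $F$, put $M=\sup\{|F(z)|:\|z-y\|\le t\}$ and choose a positive integer $p$ with $p\delta\ge2M+1$. Write
$$H_g(z)=p\,g(z)+F\bigl(z-t\,v(g)\bigr),\qquad H=\sup_{g\in D_k}H_g=T_{k,p,t}F\in\mathcal F.$$
If $g\in D_k$ and $v(g)\ne u$, then Lemma 3.1(i) gives
$$H_g(y)\le p\|y\|-p\delta+M\le p\|y\|-M-1\le H_f(y)-1\le H(y)-1.\tag{1}$$

For $r\geq 1$, choose $g_r\in D_k$ with $H_{g_r}(y+h_r)>H(y+h_r)-1/r$. Since $H_{g_r}(y+2h_r)\le H(y+2h_r)$, we have
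$$\bigl[H(y)-H_{g_r}(y)\bigr]+\Delta_rH_{g_r}(y)\le\Delta_rH(y)+2/r.\tag{2}$$
The right side tends to $0$, because $y\in A$ and $H\in\mathcal F$. Both terms on the left are nonnegative, so both tend to $0$.

Comparing the first term with (1), we see that $v(g_r)=u$ for all large $r$. For these $r$, since $\Delta_r$ annihilates linear functions,
$$\Delta_rF(y-tu)=\Delta_rH_{g_r}(y)\to0.$$
As $t$ and $u$ were chosen independently of $F$, this proves that $y-tu\in A$. ∎

## 6. Completing the proof

By Lemma 4.1, $A$ is a nonempty complete metric space. Ekeland's principle, applied to the original norm on $A$, gives $y\in A$ such that
$$\|z\|\ge\|y\|-\tfrac14\|z-y\|\qquad\text{for all }z\in A.$$
If $y\neq0$, the point $z=y-tu$ of Proposition 5.1 violates this inequality. Hence $0\in A$. Taking $F_0=\|\cdot\|^2$ in the definition of $A$, we find
$$\tfrac12\|x_r-x\|^2=2\|h_r\|^2=\Delta_rF_0(0)\to0.$$
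Thus $|||\cdot|||$ is LUR. This proves Theorem C, and with it Theorems A and B. ∎
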